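# Homology manifolds without Euclidean normal bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use epsilon-controlled $L$–theory to construct closed ENR homology manifolds whose Spivak fibrations have no reduction to a stable Euclidean bundle. There are simply connected examples in every dimension $n\ge 7$, and they receive no degree one map from a closed manifold. The construction repeatedly improves the control on a homotopy equivalence along which manifolds are glued, and needs no normal map to the space being built.

## 1 Introduction

This article decides whether the Spivak fibration of a homology manifold always comes from a Euclidean bundle. By a *homology $n$–manifold* we mean a compact Euclidean neighbourhood retract (ENR) $X$ with $H_*(X,X-x)\cong H_*(\mathbb R^n,\mathbb R^n-0)$ for all $x$.

A positive answer was asserted by Ferry and Pedersen [8]. It was used by Bryant, Ferry, Mio and Weinberger [2], who stated that a high-dimensional Poincaré complex is homotopy equivalent to a homology manifold if its periodic total surgery obstruction vanishes. Hebestreit, Land, Weiss and Winges [10] showed that the two statements cannot both hold: they found a Poincaré complex with vanishing obstruction and no Euclidean reduction. The erratum [3] makes the existence of a reduction a hypothesis. The construction of [2] begins with a normal map, so it does not apply to such a complex, and the question was left open. See Land–Volpe [11] for a recent discussion.

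We show that the answer is negative. For every odd prime $p$ and every $n\ge 2p+1$ there is a simply connected homology $n$–manifold $X$ with no Euclidean reduction, and every map to $X$ from a closed oriented $n$–manifold has degree divisible by $p$ (Theorem 7.3). This follows from an existence theorem for manifolds glued by a homotopy equivalence (Theorem 6.2).

The main tool is the fact, developed by Ranicki and Yamasaki [17], that epsilon-controlled $L$–groups are independent of the scale and form a homology theory. An obstruction measured coarsely can therefore be cancelled by one measured finely over a different space (Proposition 3.4).

We take from [2] the plan of controlling each approximation over its predecessor, and the use of dimension-raising $UV^1$ maps. No theorem of [2], [3] or [8] is used. Torsion normal invariants that die in periodic $L$–homology were exploited, for another purpose, by Dranishnikov, Ferry and Weinberger [6]. What is new here is that surgery is done only on the gluing map, whose domain shrinks at each stage.

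Sections 2–4 contain the controlled preliminaries, Sections 5 and 6 the construction, and Section 7 the examples.

## 2 Epsilon-controlled connectivity

In this section we fix terminology and collect the approximation results we need. Spaces are compact and metric.

Let $q\colon Y\to B$ be a map. A homotopy in $Y$ is an *$\epsilon$ homotopy over $B$* if the image in $B$ of each track has diameter at most $\epsilon$. A map $f\colon A\to Y$ is an *$\epsilon$ equivalence over $B$* if it has a homotopy inverse for which both homotopies are $\epsilon$ homotopies, measured by $q$ and $qf$.

We write $O(\epsilon)$ for a number at most $c\epsilon$, where $c$ may depend on the dimension $n$ of the manifolds under discussion but on nothing else. We freely use controlled homotopy extension: given a map into an ANR, an $\epsilon$ homotopy of its restriction to a closed subset extends to an $O(\epsilon)$ homotopy.

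**Definition 2.1.** A map $f\colon A\to Y$ is *$UV^k(\epsilon)$ over $B$* if the following holds. Let $(P,Q)$ be a finite polyhedral pair with $\dim P\le k+1$, and let $\alpha\colon P\to Y$ and $\alpha_0\colon Q\to A$ satisfy $f\alpha_0=\alpha|Q$. Then $\alpha_0$ extends to $\bar\alpha\colon P\to A$ with $f\bar\alpha$ $\epsilon$ homotopic to $\alpha$ over $B$, rel $Q$.

If $q$ is the identity we omit "over $B$". A map is $UV^k$ if it is $UV^k(\epsilon)$ for all $\epsilon>0$.

Only $k=1,2$ will occur. Over a point the condition says that $f$ is $(k+1)$–connected. Homotopy extension allows us to move a lifting problem by a small homotopy. Hence, with $\epsilon$ replaced by $O(\epsilon)$, the condition holds for $\epsilon$ equivalences and passes to composites and to $\epsilon$ homotopic maps.

**Lemma 2.2.** *Let $f\colon A\to Y$ and $q\colon Y\to B$ be maps of ENRs.*

1. *If $qf$ is $UV^1(\epsilon)$ and $q$ is $UV^2(\epsilon)$, then $f$ is $UV^1(O(\epsilon))$ over $B$.*
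2. *If $qf$ is $UV^2(\epsilon)$ and $f$ is $UV^2(\epsilon)$ over $B$, then $q$ is $UV^2(O(\epsilon))$.*

*Proof.* (1) Given a lifting problem $(\alpha,\alpha_0)$ for $f$, solve $(q\alpha,\alpha_0)$ for $qf$. This gives $\bar\alpha$ and an $\epsilon$ homotopy $H\colon qf\bar\alpha\simeq q\alpha$ rel $Q$. The maps $f\bar\alpha$, $\alpha$ and the constant homotopy on $Q$ lift $H$ to $Y$ over $P\times\partial I\cup Q\times I$. Since $\dim P\times I\le3$, this lift extends to $\bar H\colon P\times I\to Y$ with $q\bar H$ within $\epsilon$ of $H$. Then $\bar H$ is the required homotopy.

(2) Given a lifting problem $(\alpha,\alpha_0)$ for $q$, the map $\alpha_0$ is $\epsilon$ homotopic over $B$ to a map $f\beta_0$. Move the problem by this homotopy, solve it for $qf$, and compose the solution with $f$. ∎

The next result is the controlled form of a theorem of Bestvina and Walsh.

**Theorem 2.3** (Bryant–Ferry–Mio [1]). *Let $M$ be a compact connected topological manifold of dimension at least $2k+3$, and let $B'$ be a connected finite polyhedron with a map to a metric space $B$. If $f\colon M\to B'$ is $UV^k(\epsilon)$ over $B$, then $f$ is $c(k)\epsilon$ homotopic over $B$, rel $\partial M$, to a $UV^k$ map. The constant $c(k)$ depends only on $k$.*

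**Lemma 2.4.** *For every compact ENR $Y$ and $\eta>0$ there are a finite polyhedron $B'$ and an $\eta$ equivalence $B'\to Y$ over $Y$.*

*Proof.* By the theorems of Edwards and Chapman [4], $Y\times I^\infty\cong P\times I^\infty$ for a finite polyhedron $P$. Restrict the projection onto $Y$ to $P\times I^l$, with $l$ large. ∎

**Lemma 2.5.** *Let $N$ be a compact PL manifold of dimension $m\ge6$, and let $\eta>0$. There is a decomposition $N=R\cup N_1$ into codimension zero PL submanifolds, with $N_1\subset\operatorname{int}N$ and $R\cap N_1=\partial N_1$, such that:*

1. *up to homotopy, $R$ is obtained from $\partial N$ by attaching cells of dimension at most $2$;*
2. *the inclusion $N_1\subset N$ is $UV^1(\eta)$;*
3. *the inclusion $\partial(N_1\times I)\subset N_1\times I$ is $UV^2(\eta)$ over $N$.*

*Proof.* Triangulate $N$ finely, and let $R$ be the second derived neighbourhood of $K=\partial N\cup N^{(2)}$. This gives (1).

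A $2$–complex can be pushed off $K$ by a collar and general position, and $N-K$ deforms into $N_1$ by small moves. This gives (2).

The submanifold $N_1$ is a regular neighbourhood of the dual complex $K^*$, of dimension $m-3$. A $3$–complex in $N_1\times I$ can be pushed off $K^*\times\{1/2\}$, which has codimension $4$. It can then be pushed into the boundary by a deformation that is small over $N$. This gives (3). ∎

We call such a decomposition *fine* when $\eta$ is small.

## 3 Epsilon-controlled surgery

In this section we recall controlled surgery and use it to pass from one control space to another.

Let $\mathbb L$ be the $4$–periodic quadratic $L$–spectrum of $\mathbb Z$. Let $\mathbb L\langle1\rangle$ be its $1$–connective cover, with zeroth space $G/TOP$. The normal invariants of a compact oriented $m$–manifold $N$ form the finitely generated abelian group
$$\mathcal N(N)=H^0(N,\partial N;\mathbb L\langle1\rangle)\cong H_m(N;\mathbb L\langle1\rangle)$$
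(see Ranicki [16, §18]). A map $u\colon N\to B$ induces $u_*\colon\mathcal N(N)\to H_m(B;\mathbb L)$.

Write $L_j^{\delta,\epsilon}(B)$ for the group of $j$–dimensional $\epsilon$–controlled quadratic Poincaré complexes over $\mathbb Z$ on $B$, modulo $\delta$–controlled cobordism.

**Theorem 3.1** (Ranicki–Yamasaki [17, §8], Pedersen–Yamasaki [14]; see also [13]). *Let $B$ be a finite polyhedron and $j\ge0$. For $\delta$ sufficiently small and $0<\epsilon\ll\delta$, assembly is an isomorphism $H_j(B;\mathbb L)\cong L_j^{\delta,\epsilon}(B)$, compatible with relaxation of control.*

Given $u\colon N\to B$, an *$\epsilon$ structure* on $N$ is a map $h\colon N'\to N$ from a compact topological manifold which is a homeomorphism on the boundary and an $\epsilon$ equivalence over $B$ rel boundary. Structures $h,h'$ are *$\epsilon$ isomorphic* if $h'\phi$ is $\epsilon$ homotopic to $h$ over $B$, rel boundary, for some homeomorphism $\phi$.

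Suppose $u$ is $UV^1(\delta)$, with $\delta$ below a threshold depending only on $B$ and $m$. A normal bordism $V$, rel boundary, between $\delta$ structures then has a *controlled surgery obstruction*
$$\sigma_B(V)\in H_{m+1}(B;\mathbb L),$$
the class of its controlled quadratic kernel under Theorem 3.1. We use the controlled surgery exact sequence in the following form.

**Theorem 3.2** (Pedersen–Quinn–Ranicki [13], Ferry [7]). *Let $B$ be a finite polyhedron and $m\ge6$. For every sufficiently small $\epsilon>0$ there is $\delta>0$ such that the following hold for every compact oriented $m$–manifold $N$ and every $UV^1(\delta)$ map $u\colon N\to B$.*

1. *If $\xi\in\mathcal N(N)$ and $u_*\xi=0$, then $\xi$ is the normal invariant of an $\epsilon$ structure.*
2. *Given a $\delta$ structure $h$ and $a\in H_{m+1}(B;\mathbb L)$, there is a normal bordism $V$ from $h$ to an $\epsilon$ structure with $\sigma_B(V)=a$.*
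3. *Two $\delta$ structures joined by a normal bordism $V$ with $\sigma_B(V)=0$ are $\epsilon$ isomorphic.*

**Remark.** By Theorem 2.3 it makes no difference whether this is stated for $UV^1$ maps or for $UV^1(\delta)$ maps. The obstruction inherits the formal properties of the quadratic kernel. It is additive under union of bordisms. It is unchanged by a small homotopy of $u$, and by adjoining a product region on which the normal map is a homeomorphism. For $b\colon B'\to B$ we have $b_*\sigma_{B'}=\sigma_B$ when the control over $B'$ is fine enough, by the functoriality in [17, §3] and the naturality of assembly.

**Lemma 3.3.** *Let $N=R\cup N_1$ be as in Lemma 2.5. Every element of odd order in $\mathcal N(N)$ is the image of an element of odd order in $\mathcal N(N_1)$, under extension by the identity of $R$.*

*Proof.* The triple $(N,R,\partial N)$ gives an exact sequence
$$H^{-1}(R,\partial N;\mathbb L\langle1\rangle)\to\mathcal N(N_1)\to\mathcal N(N)\to H^0(R,\partial N;\mathbb L\langle1\rangle).$$
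The groups $\pi_j\mathbb L\langle1\rangle$ for $j=0,1,2,3$ are $0,0,\mathbb Z/2,0$, so the outer terms are finite $2$–groups. An element of odd order therefore lifts to a torsion element. Take the odd part of that lift. ∎

**Proposition 3.4.** *Let $B$ be a finite polyhedron, $m\ge6$ and $\epsilon>0$. There is $\delta>0$ with the following property. Suppose given a compact oriented PL $m$–manifold $N$, a finite polyhedron $B'$, maps $N\xrightarrow{u'}B'\xrightarrow{b}B$, and a $\delta$ structure $h$ on $N$ over $B$, such that:*

- *$u'$ is $UV^1$ and $bu'$ is $UV^1(\delta)$;*
- *$b_*\colon H_{m+1}(B';\mathbb L)\to H_{m+1}(B;\mathbb L)$ is onto;*
- *the normal invariant $\xi$ of $h$ has odd order, and $u'_*\xi=0$.*

*Then, for every $\eta>0$ and every sufficiently fine decomposition $N=R\cup N_1$, there is an $\eta$ structure $h_1$ on $N_1$ over $B'$, with normal invariant of odd order, such that $h_1\cup1_R$ is $\epsilon$ isomorphic to $h$ over $B$.*

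*Proof.* Take $\delta$ from Theorem 3.2 for $(B,\epsilon)$. Decrease $\eta$ so that $\eta$ structures over $B'$ are $\delta$ structures over $B$ and the naturality formula applies. Take $\eta_1\le\eta$ from Theorem 3.2 for $(B',\eta)$, and $\eta_2\le\eta_1$ from Theorem 3.2 for $(B',\eta_1)$. If the decomposition is fine enough, $u'|N_1$ is $UV^1(\eta_2)$.

Lift $\xi$ to $\xi_1\in\mathcal N(N_1)$ of odd order. In homology, extension by the identity is induced by $N_1\subset N$, so $u'_*\xi_1=u'_*\xi=0$. By Theorem 3.2(1), $\xi_1$ is represented by an $\eta_1$ structure $g$ over $B'$. The structures $h$ and $g\cup1_R$ have the same normal invariant, so there is a normal bordism $V$ from the first to the second.

Choose $a\in H_{m+1}(B';\mathbb L)$ with $b_*a=-\sigma_B(V)$. By Theorem 3.2(2) there is a normal bordism $V_1$ from $g$ to an $\eta$ structure $h_1$ with $\sigma_{B'}(V_1)=a$. Following $V$ by $V_1\cup(R\times I)$ gives a normal bordism from $h$ to $h_1\cup1_R$. Its obstruction over $B$ is $\sigma_B(V)+b_*a=0$. Apply Theorem 3.2(3). ∎

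## 4 Seamed manifolds

In this section we introduce the spaces that will approximate our homology manifolds, and show that they satisfy controlled Poincaré duality. From now on $n\ge7$.

**Definition 4.1.** Let $N$ be a compact oriented PL $(n-1)$–manifold. Let $h\colon N'\to N$ be a homotopy equivalence rel boundary from a topological manifold, identifying $\partial N'$ with $\partial N$, and orient $N'$ by $h$. The mapping cylinder $Z=Z(h)$ contains the closed manifold
$$\partial Z=N\cup(\partial N\times I)\cup-N'.$$
A *seamed manifold* is a connected space $Y=Y(h)=W\cup_{\partial Z}Z$, where $W$ is a compact oriented topological $n$–manifold with boundary $-\partial Z$. A *control map* is a map $q\colon Y\to B$ with $q|Z=u\rho$, where $\rho\colon Z\to N$ is the projection and $u=q|N$.

The space $Y$ is obtained from $W$ by attaching $N'\times I$ along its boundary. It is thus an $n$–dimensional compact ENR, with a fundamental class $[Y]\in H_n(Y)$. We allow $\partial N$ to be empty and $W$ to be disconnected.

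If $h$ is a $\delta$ structure over $B$, then the map
$$\theta\colon(Z,\partial Z)\to(N\times I,\partial(N\times I)),\qquad (x,t)\mapsto(h(x),t),$$
is an $O(\delta)$ equivalence over $B$ both on $Z$ and on $\partial Z$.

**Lemma 4.2.** *Let $q\colon Y(h)\to B$ be a control map, and let $h'$ be $\epsilon$ homotopic to $h$ over $B$, rel boundary. There is an $O(\epsilon)$ equivalence $e\colon Y(h')\to Y(h)$ over $B$, of degree one, which is the identity on $W$. The restriction $e|Z(h')$ is $O(\epsilon)$ homotopic over $B$ to $\rho\colon Z(h')\to N\subset Y(h)$.*

*Proof.* The two attaching maps $\partial(N'\times I)\to W$ are $\epsilon$ homotopic. Map a thin collar of $\partial(N'\times I)$ by this homotopy, and stretch the complement of the collar over $N'\times I$. This defines $e$, and the reversed homotopy defines an inverse. Each composite deforms to the identity by cancelling the homotopy against its reverse, with tracks of size $O(\epsilon)$. For the last assertion, compose $e$ with the deformation of $Z(h')$ onto $N$. ∎

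**Lemma 4.3.** *Let $q\colon Y(h)\to B$ be a control map. Suppose that $h$ is an $\eta$ structure and that $\partial(N\times I)\subset N\times I$ is $UV^2(\eta)$ over $B$. Then $W\subset Y$ is $UV^2(O(\eta))$ over $B$.*

*Proof.* Using $\theta$, we see that $\partial Z\subset Z$ is $UV^2(O(\eta))$ over $B$. Let $\alpha\colon(P,Q)\to(Y,W)$ be given, with $\dim P\le3$. Choose a polyhedral neighbourhood $P_0$ of $\alpha^{-1}Z$ that maps into the union of $Z$ and a thin collar of $\partial W$. After a small push along the collar, $P_0$ maps into $Z$, while its frontier and $Q\cap P_0$ map into $\partial Z$. Deform $\alpha|P_0$ into $\partial Z$ relative to these subsets. ∎

We need only a homological form of controlled duality. Let $F$ be a covariant functor from the open subsets of $B$ to abelian groups. Call $F$ *$\delta$ null* if every map $F(U)\to F(U^\delta)$ is zero, where $U^\delta$ is the open $\delta$ neighbourhood of $U$. A natural transformation is a *$\delta$ isomorphism* if its kernel and cokernel are $\delta$ null.

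Subquotients of $\delta$ null functors are $\delta$ null, and extensions are $2\delta$ null. So the five lemma and the two-out-of-three property hold for $\delta$ isomorphisms, with $O(\delta)$ in the conclusions.

**Definition 4.4.** A compact ENR $Y$, with a class $[Y]\in H_n(Y)$ and a map $q\colon Y\to B$, has *$\delta$ duality over $B$* if
$$\cap[Y]\colon H_c^*(q^{-1}U)\to H_{n-*}(q^{-1}U)$$
is a $\delta$ isomorphism.

Part (3) below is the familiar link between controlled duality and homology manifolds; compare Quinn [15].

**Proposition 4.5.**

1. *If $q\colon Y(h)\to B$ is a control map and $h$ is a $\delta$ structure, then $Y(h)$ has $O(\delta)$ duality over $B$.*
2. *If $Y$ has $\delta$ duality over $B$, and $f\colon Y'\to Y$ is a $\delta$ equivalence over $B$ with $f_*[Y']=[Y]$, then $Y'$ has $O(\delta)$ duality over $B$.*
3. *If $X$ has $\epsilon$ duality over itself for all $\epsilon>0$, then $X$ is a homology $n$–manifold.*

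*Proof.* (1) Put $G=q^{-1}U$. Cap product gives a map of long exact sequences, commuting up to sign:
$$\begin{array}{ccccc}
H_c^*(G-Z)&\to&H_c^*(G)&\to&H_c^*(G\cap Z)\\
\downarrow&&\downarrow&&\downarrow\\
H_{n-*}(G\cap W)&\to&H_{n-*}(G)&\to&H_{n-*}(G\cap Z,G\cap\partial Z).
\end{array}$$
The left arrow is Poincaré duality for the manifold $G\cap\operatorname{int}W$. The $O(\delta)$ isomorphisms induced by $\theta$ compare the right arrow with Lefschetz duality for the manifold $u^{-1}U\times I$. Apply the five lemma.

(2) A controlled homotopy inverse shows that $f_*$ on $H_*$ and $f^*$ on $H^*_c$ are $O(\delta)$ isomorphisms. For the latter, use $H_c^*(G)=\check H^*(Y,Y-G)$. Now apply the formula $f_*(f^*x\cap[Y'])=x\cap[Y]$.

(3) Both $H_c^*(U)$ and $H_*(U)$ are direct limits over the open sets $U_0$ with $\overline{U_0}\subset U$. Each such $U_0$ satisfies $U_0^\epsilon\subset U$ for some $\epsilon$. So cap product is an isomorphism for every open $U$. The five lemma for $X-x\subset X$ then gives $H_{n-j}(X,X-x)\cong H^j(\{x\})$. ∎

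## 5 Improving the control

In this section we carry out the inductive step of the construction.

**Definition 5.1.** A seamed manifold $Y=Y(h)$ with a control map $q\colon Y\to B$ is *$\delta$ admissible over $B$* if:

- (A1) $u=q|N$ is $UV^1(\delta)$, and $h$ is a $\delta$ structure over $B$;
- (A2) the inclusion $j\colon N\to Y$ is $UV^1(\delta)$ over $B$;
- (A3) $q_*\colon H_n(Y;\mathbb L)\to H_n(B;\mathbb L)$ is onto;
- (A4) the normal invariant $\xi$ of $h$ has odd order, and $j_*\xi=0$ in $H_{n-1}(Y;\mathbb L)$.

**Proposition 5.2.** *For every finite polyhedron $B$ and $\epsilon>0$ there is $\delta=\delta(B,\epsilon)>0$ with the following property. Let $Y$ be $\delta$ admissible over $B$, and let $r\colon B'\to Y$ be a $\delta$ equivalence over $B$ from a finite polyhedron. Then for every $\delta'>0$ there is a seamed manifold $Y'$, with a control map $q'\colon Y'\to B'$, such that:*

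1. *$Y'$ is $\delta'$ admissible over $B'$;*
2. *$rq'\colon Y'\to Y$ is an $\epsilon$ equivalence over $B$, of degree one.*

*Proof.* Let $\gamma>0$. Choose $\delta\le\gamma$ so small that the quantities $O(\delta)$ below meet the requirement of Proposition 3.4 for $(B,\gamma)$ and $m=n-1$. We will obtain (2) with $O(\gamma)$ in place of $\epsilon$, which suffices. Put $b=qr\colon B'\to B$, and let $s$ be a controlled homotopy inverse of $r$.

*Step 1: a new control map on $N$.* By (A2), $sj\colon N\to B'$ is $UV^1(O(\delta))$ over $B$. By Theorem 2.3 it is $O(\delta)$ homotopic over $B$ to a $UV^1$ map $u'\colon N\to B'$. Then $bu'$ is $O(\delta)$ homotopic to $u$. By (A1), $bu'$ is $UV^1(O(\delta))$ and $h$ is an $O(\delta)$ structure with respect to it. By (A3), $b_*$ is onto in degree $n$. By (A4), $u'_*\xi=s_*j_*\xi=0$.

*Step 2: a new seam.* Fix $\eta>0$, small compared with $\delta'$. Take it also so small that sets of diameter $O(\eta)$ in $B'$ have images of diameter at most $\gamma$ in $B$.

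Proposition 3.4 gives a decomposition $N=R\cup N_1$ and an $\eta$ structure $h_1$ on $N_1$ over $B'$. Its normal invariant $\xi_1$ has odd order and maps to $\xi$. After identifying domains by a homeomorphism, $h'=h_1\cup1_R$ is $\gamma$ homotopic to $h$, rel boundary, as measured by $bu'$. We take the decomposition so fine that $u'|N_1$ is $UV^1(\eta)$ and $\partial(N_1\times I)\subset N_1\times I$ is $UV^2(\eta)$ over $B'$.

Let $Y'=Y(h')$. Since $Z(h')=Z(h_1)\cup(R\times I)$, we have
$$Y'=W_1\cup Z(h_1),\qquad W_1=W\cup(R\times I).$$
Here $W_1$ is a manifold with boundary $-\partial Z(h_1)$. We regard $Y'$ as a seamed manifold by means of $h_1$.

By Lemma 4.2, $se\colon Y'\to B'$ is an $O(\gamma)$ equivalence over $B$. On $Z(h')$ it is $O(\gamma)$ homotopic to $sj\rho$, and hence to $u'\rho$. Extend this homotopy over $Y'$. We obtain an $O(\gamma)$ equivalence $e_1\colon Y'\to B'$ over $B$ with $e_1|Z(h_1)=u'\rho$.

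*Step 3: a new control map on $W_1$.* By Lemma 4.3, applied to the control map $e_1$, the inclusion $W_1\subset Y'$ is $UV^2(O(\eta))$ over $B'$. In particular $W_1$ is connected, and $e_1|W_1$ is $UV^2(O(\gamma))$ over $B$. As $n\ge7$, Theorem 2.3 gives an $O(\gamma)$ homotopy over $B$, rel $\partial W_1$, from $e_1|W_1$ to a $UV^2$ map. Extend it by the constant homotopy on $Z(h_1)$, and call the resulting control map $q'$. It is $O(\gamma)$ homotopic to $se$ over $B$, which proves (2).

*Step 4: admissibility.* Condition (A1) was arranged in Step 2.

Lemma 4.3 applies also to $q'$, so $W_1\subset Y'$ is $UV^2(O(\eta))$ as measured by $q'$. Since $q'|W_1$ is $UV^2$, Lemma 2.2(2) shows that $q'$ is $UV^2(O(\eta))$. Lemma 2.2(1) then shows that $N_1\subset Y'$ is $UV^1(O(\eta))$ over $B'$. This is (A2).

Finally, $q'$ is a homotopy equivalence. This gives (A3). It also gives (A4), because $q'_*$ carries the image of $\xi_1$ in $H_{n-1}(Y';\mathbb L)$ to $u'_*\xi_1=0$. ∎

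## 6 Passage to the limit

In this section we iterate Proposition 5.2 and take the inverse limit.

**Lemma 6.1.** *Let $p_i\colon Y_{i+1}\to Y_i$ $(i\ge0)$ be maps of compact ENRs of dimension at most $n$, with metrics satisfying*
$$d_i(p_ix,p_iy)\le d_{i+1}(x,y)\le d_i(p_ix,p_iy)+2^{-i}.\tag{$*$}$$
*Suppose that $p_i$ is a $2^{-i}$ equivalence over $Y_{i-1}$ for every $i\ge1$. Then $X=\varprojlim Y_i$ is a compact ENR, and for $i\ge1$ the projection $\pi_i\colon X\to Y_i$ is an $O(2^{-i})$ equivalence over $Y_i$.*

*Proof.* The formula $d(x,y)=\lim d_i(\pi_ix,\pi_iy)$ defines a compatible metric on $X$, and
$$d_i(\pi_ix,\pi_iy)\le d(x,y)\le d_i(\pi_ix,\pi_iy)+2^{1-i}.\tag{$**$}$$
Let $g_i$ be a controlled homotopy inverse of $p_i$. By $(*)$, the homotopies $p_ig_i\simeq1$ and $g_ip_i\simeq1$ have tracks of diameter $O(2^{-i})$ in $d_i$ and $d_{i+1}$ respectively.

Fix $i$, and consider the maps $g_{l-1}\cdots g_i\colon Y_i\to Y_l$. After projection to any fixed $Y_k$, consecutive ones are $O(2^{-l})$ homotopic. They therefore converge to a map $s_i\colon Y_i\to X$, and $s_i=s_{i+1}g_i$. Concatenating the homotopies gives an $O(2^{-i})$ homotopy $\pi_is_i\simeq1$. It follows from $(**)$ that
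$$d(s_ix,s_iy)\le d_i(x,y)+O(2^{-i}),\qquad d(s_i\pi_iz,z)=O(2^{-i}).$$

By the first estimate, $s_i\pi_i=s_{i+1}g_ip_i\pi_{i+1}$ is $O(2^{-i})$ homotopic in $X$ to $s_{i+1}\pi_{i+1}$. By the second, these homotopies concatenate to an $O(2^{-i})$ homotopy $s_i\pi_i\simeq1_X$. This proves the assertion about $\pi_i$.

It also shows that $X$ is dominated by ANRs through arbitrarily small homotopies. By Hanner's theorem [9], $X$ is an ANR. As an inverse limit of compacta of dimension at most $n$, it has dimension at most $n$, so it is an ENR. ∎

**Theorem 6.2.** *Let $C$ and $D$ be compact simply connected PL $n$–manifolds, $n\ge7$, with simply connected boundaries. Let $h\colon\partial D\to\partial C$ be a homotopy equivalence whose topological normal invariant has odd order, and suppose that $\partial C\to C\cup_hD$ is $2$–connected. Then $C\cup_hD$ is homotopy equivalent to a homology $n$–manifold.*

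*Proof.* Put $N=\partial C$, $N'=\partial D$ and $W=C\sqcup D$, suitably oriented. Then $Y_1=Y(h)$ is homotopy equivalent to $C\cup_hD$.

We claim that $Y_1$ is $\delta$ admissible over a point for every $\delta$. Only the equation $j_*\xi=0$ needs proof. The symmetrization of a normal invariant is the difference of the symmetric $L$–theory fundamental classes [16, Proposition 18.3]:
$$(1+T)\xi=h_*[N']_{\mathbb L}-[N]_{\mathbb L}.$$
Both terms on the right vanish in $Y_1$, because $N'$ and $N$ bound the manifolds $D$ and $C$ there. Symmetrization of periodic $L$–theory is an equivalence after inverting $2$. So $j_*\xi\in H_{n-1}(Y_1;\mathbb L)$ is killed by a power of $2$. It also has odd order, and hence is zero.

Let $B_0=Y_0$ be a point. We construct seamed manifolds $Y_i$, finite polyhedra $B_i$, and maps
$$Y_{i+1}\xrightarrow{q_{i+1}}B_i\xrightarrow{r_i}Y_i,\qquad p_i=r_iq_{i+1}.$$
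We require that $r_i$ does not increase distances, and that $Y_{i+1}$ is $\delta_i$ admissible over $B_i$, where
$$\delta_i=\min\{2^{-i},\ \delta(B_i,2^{-i-1})\}.$$

The case $i=0$ has just been done. Suppose $Y_i$ and $q_i$ are given, with $i\ge1$. Define $d_i$ by adding to the pullback of $d_{i-1}$ a compatible metric of diameter at most $2^{1-i}$, so that $(*)$ holds. By Lemma 2.4, choose a finite polyhedron $B_i$ and a $\delta_{i-1}$ equivalence $r_i\colon B_i\to Y_i$ over $B_{i-1}$. Give $B_i$ a compatible metric dominating the pullback of $d_i$. This determines $\delta_i$. Proposition 5.2, with $\delta'=\delta_i$, supplies $Y_{i+1}$ and $q_{i+1}$. The map $p_i$ has degree one and is a $2^{-i}$ equivalence over $B_{i-1}$, hence over $Y_{i-1}$.

By Lemma 6.1, $X=\varprojlim Y_i$ is a compact ENR homotopy equivalent to $Y_1$. Let $[X]\in H_n(X)$ be the class that projects to every $[Y_i]$, $i\ge1$.

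By Proposition 4.5(1), $Y_{i+1}$ has $O(2^{-i})$ duality over $B_i$, hence over $Y_i$. Applying Proposition 4.5(2) to $\pi_{i+1}$, we find that $X$ has $O(2^{-i})$ duality over $Y_i$.

Now let $U\subset X$ be open, and let $U'$ be the $2^{-i}$ neighbourhood of $\pi_iU$. By $(**)$,
$$U\subset\pi_i^{-1}U',\qquad \pi_i^{-1}\bigl((U')^{O(2^{-i})}\bigr)\subset U^{O(2^{-i})}.$$
So $X$ has $O(2^{-i})$ duality over itself, for every $i$. Apply Proposition 4.5(3). ∎

## 7 Spivak fibrations

We now apply Theorem 6.2 to complexes with no Euclidean reduction. Let $p$ be an odd prime. Cohomology has coefficients in $\mathbb F_p$ unless otherwise stated, $\beta$ is the Bockstein, and $\mathcal P^1$ is the first Steenrod power. The following obstruction is classical and goes back to Thom [18].

**Lemma 7.1.** *Let $X$ be an oriented $n$–dimensional Poincaré complex whose Spivak fibration has a Euclidean reduction. Then $\mathcal P^1\beta\colon H^{n-2p+1}(X)\to H^n(X)$ is zero.*

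*Proof.* Let $t$ be the Thom class, and write $\mathcal P^1t=wt$ with $w\in H^{2p-2}(X)$. By Sullivan's theorem, oriented stable Euclidean bundles are orientable for $K$–theory with $2$ inverted (see [12, Chapter 5]). The first $p$–primary differential in the Atiyah–Hirzebruch spectral sequence reduces mod $p$ to a unit multiple of $\beta\mathcal P^1$. Hence $\beta\mathcal P^1t=0$, and so $\beta w=0$.

The top homology class of the Thom space is spherical. For $x\in H^{n-2p+1}(X)$ we therefore have
$$0=\mathcal P^1(\beta x\cdot t)=(\mathcal P^1\beta x+\beta x\cdot w)\,t.$$
Finally, $\beta x\cdot w=\beta(xw)$ vanishes, since $X$ is oriented. ∎

**Proposition 7.2.** *For every $n\ge2p+1$ there are $C$, $D$ and $h$ satisfying the hypotheses of Theorem 6.2 such that $\mathcal P^1\beta$ is nonzero on $H^{n-2p+1}(C\cup_hD)$.*

*Proof.* Put $k=n-2p+1\ge2$ and $P=S^k\cup_pe^{k+1}$. There is a map $\alpha\colon S^{n-1}\to P$ whose composite with the collapse $P\to S^{k+1}$ is detected by $\mathcal P^1$. For $k\ge3$, take a coextension of the element $\alpha_1\in\pi_{k+2p-3}(S^k)$ of order $p$. For $k=2$, use the theorem of Cohen and Neisendorfer [5] that the Adams map desuspends to a map $\Sigma^{2p-2}P\to P$, and restrict to the bottom cell. In the complex
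$$P_\alpha=P\cup_\alpha e^n$$
a generator $x\in H^k(P_\alpha)$ satisfies $\mathcal P^1\beta x\ne0$.

*The manifold $C$.* Up to homotopy, $S^1\cup_pe^2$ is a polyhedron in $\mathbb R^4$. By suspension, $P$ is one in $\mathbb R^{k+3}\subset\mathbb R^{n-2}$. Let $C$ be its regular neighbourhood in $\mathbb R^n$, and let $i\colon N=\partial C\to C$ be the inclusion.

The spine has codimension $2p-2\ge4$, so $i$ is $3$–connected and $N$ is simply connected. Since $C$ is a product with an interval, $i$ has a homotopy section. Since $C$ is acyclic after inverting $p$, the manifold $N$ is a $\mathbb Z[1/p]$–homology sphere.

*The manifold $D$.* Identify $C$ with $P$ up to homotopy. Pinching a disc in $N$, define
$$g\colon N\longrightarrow N\vee S^{n-1}\xrightarrow{\ (i,\alpha)\ }C,$$
and let $E$ be the mapping cylinder of $g$. The maps $g$ and $i$ agree outside a disc, and $\dim P<n-2$. So they induce the same maps on integral homology and cohomology, and $g$ also has a homotopy section.

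We claim that $(E,N)$ is a Poincaré pair. The map $g_*$ is onto, so the boundary map identifies $H_*(E,N;\mathbb Z)$ with $\ker g_*=\ker i_*$, shifted by one degree. Let $[E]$ correspond to $[N]$. Under this identification, $y\cap[E]$ becomes $\pm\, i^*y\cap[N]$. Lefschetz duality for $C$ says precisely that this assignment is an isomorphism from $H^*(C;\mathbb Z)$ onto $\ker i_*$. This proves the claim.

The Spivak fibration of $E$ restricts to that of $N$, which is trivial because $N$ is a hypersurface in $\mathbb R^n$. As $g$ has a homotopy section, the Spivak fibration of $E$ is trivial. Hence $(E,N)$ receives a degree one PL normal map. Both $E$ and $N$ are simply connected, so Wall's $\pi$–$\pi$ theorem [19, Theorem 3.3] gives a compact PL manifold $D$ and a homotopy equivalence $(D,\partial D)\to(E,N)$. Let $h\colon\partial D\to N$ be its restriction.

*The hypotheses of Theorem 6.2.* By duality, $(C,N)$ and $(E,N)$ have no integral homology in degrees at most $3$. All the spaces are simply connected, so $N\to C\cup_hD$ is $2$–connected.

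Since $N$ is a $2$–local homology sphere, the surgery obstruction homomorphism
$$\mathcal N(N)=H_{n-1}(N;\mathbb L\langle1\rangle)\to H_{n-1}(\mathrm{pt};\mathbb L\langle1\rangle)=L_{n-1}(\mathbb Z)$$
is an isomorphism after localizing at $2$. Its kernel is therefore finite of odd order. This kernel contains the normal invariant of the homotopy equivalence $h$.

*The operation.* The space $C\cup_hD$ is homotopy equivalent to the double mapping cylinder of $i,g\colon N\to P$. In $P_\alpha$ these two maps are homotopic, by a homotopy that covers the $n$–cell once. This defines a map $f\colon C\cup_hD\to P_\alpha$ of degree $\pm1$ on that cell. Therefore $\mathcal P^1\beta f^*x=f^*\mathcal P^1\beta x\ne0$. ∎

**Theorem 7.3.** *For every odd prime $p$ and every $n\ge2p+1$ there is a simply connected closed ENR homology $n$–manifold $X$ such that:*

1. *the Spivak fibration of $X$ has no reduction to a stable Euclidean bundle;*
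2. *every map from a closed oriented topological $n$–manifold to $X$ has degree divisible by $p$.*

*In particular, homology manifolds without Euclidean reductions exist in every dimension $n\ge7$.*

*Proof.* Proposition 7.2 and Theorem 6.2 give a simply connected homology $n$–manifold $X$ and a class $y$ with $\langle\mathcal P^1\beta y,[X]\rangle\ne0$. Lemma 7.1 gives (1). Let $\phi\colon M\to X$ be a map from a closed oriented $n$–manifold. Lemma 7.1 applies to $M$, so
$$\deg\phi\cdot\langle\mathcal P^1\beta y,[X]\rangle=\langle\mathcal P^1\beta\phi^*y,[M]\rangle=0\in\mathbb F_p.$$
This gives (2). ∎

**Remarks.** (1) Although simply connected, $X$ is not homotopy equivalent to a closed manifold. In particular it has no resolution. This proves the existence of non-resolvable homology manifolds without computing Quinn's resolution obstruction [15].

(2) Homology manifolds represent integral homology classes that no topological manifold represents. Dimension $7$ is the least in which this can happen, since by Thom [18] every class of lower dimension is represented by a smooth manifold.

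(3) Theorem 6.2 covers the complexes described in its statement. We do not prove that every Poincaré complex with vanishing periodic total surgery obstruction is homotopy equivalent to a homology manifold.
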